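\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Rc}{\check R}
\newcommand{\ih}{\tfrac i2}
\newcommand{\hf}{\tfrac12}

\title[The higher spin 6-vertex model and the thermodynamic Bethe ansatz]{The periodic higher spin 6-vertex model and a proof of the thermodynamic Bethe ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The accepted solution of the spin $\ell/2$ generalization of the $6$-vertex model with periodic boundary conditions, and of the associated spin chain, rests on the string hypothesis or on an assumption about the zeros of the fused transfer matrices.

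We prove the latter assumption for the isotropic model and every $\ell$. It follows that the thermodynamic Bethe ansatz equations of Takahashi, Gaudin and Babujian give the free energy of the chain at every temperature and magnetic field, for both signs of the coupling. The case $\ell=1$ is the Heisenberg chain. We also determine the ground state energy for every even length, and prove that the finite size and low temperature corrections are governed by the central charge $c=3\ell/(\ell+2)$.
\end{abstract}

\maketitle

\section*{Introduction}

The fusion procedure of Kulish, Reshetikhin and Sklyanin~\cite{KRS} turns the $6$-vertex model into an integrable model whose edges carry spin $\ell/2$. With domain wall boundary conditions its partition function is a determinant~\cite{CFK}. Fonseca and Balogh~\cite{FB} identified this determinant, at a root of unity, with a Macdonald polynomial, by locating enough of its zeros.

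With periodic boundary conditions no such formula is available, and one has to find the largest eigenvalue of a transfer matrix. This matrix commutes with the Hamiltonian of a spin chain. In the isotropic case the chain is the Heisenberg chain for $\ell=1$, and the chain of Takhtajan~\cite{Takh} and Babujian~\cite{Bab} for $\ell\geq2$.

\medskip

In 1971 Takahashi~\cite{Tak} and Gaudin~\cite{Gau} expressed the free energy of the Heisenberg chain through an infinite system of integral equations, now called the \emph{thermodynamic Bethe ansatz} (TBA). Babujian~\cite{Bab} extended the system to all $\ell$. From its low temperature behaviour Affleck~\cite{Aff} identified the continuum limit as the $SU(2)$ Wess--Zumino--Witten model of level $\ell$, with central charge $c=3\ell/(\ell+2)$. These derivations assume that the Bethe roots are arranged in strings.

A second derivation avoids strings. It writes the free energy in terms of the quantum transfer matrix~\cite{MSuz,Klu}, and converts the functional relations between fused transfer matrices into integral equations by the method of Kl\"umper and Pearce~\cite{KP}; see~\cite{KSS}, and~\cite{JSuz} for higher spin. It needs a different assumption, supported by numerical computation: the dominant eigenvalues have no zeros in a certain strip.

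\medskip

The rigorous results that we know of concern $\ell=1$. The ground state energy per site and the free energy of the $6$-vertex model are established in~\cite{YY,Koz,DKKMT}, and convergence of the height function to the Gaussian free field, for $-1\leq\Delta\leq-\frac12$, in~\cite{DKLM}. The Bethe ansatz analysis in this case uses the fact that the ground state roots are real, which fails for $\ell\geq2$. At positive temperature, G\"ohmann, Goomanee, Kozlowski and Suzuki~\cite{GGKS} justified the quantum transfer matrix solution when the temperature is high enough. We are not aware of an earlier proof valid at all temperatures, even for $\ell=1$.

The aim of this paper is to prove the assumption on the zeros, for every $\ell$, and to derive its consequences. We obtain:
\begin{itemize}
\item the TBA formula for the free energy, at all temperatures and fields, for the antiferromagnet and for the ferromagnet (Theorem~\ref{thm:free});
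\item the largest eigenvalue of the transfer matrix and the ground state energy, for every even length (Theorem~\ref{thm:cyl});
\item the universal finite size and low temperature terms predicted in~\cite{Aff,BCN}, with $c=3\ell/(\ell+2)$ (Theorem~\ref{thm:c}).
\end{itemize}
We treat the isotropic model, which is the limit $q\to1$ of the model of~\cite{FB}.

The proof uses no Bethe roots. On the real line the functional relations contain no subtraction. This prevents zeros from entering the strip when the twist is varied, and it gives a maximum principle showing that an eigenvalue without zeros dominates all the others. Following a state from an explicitly solvable limit is an idea that goes back to Yang and Yang~\cite{YY}.

\subsection*{Outline of the paper}
The first two sections are preparatory. Section~\ref{sec:model} recalls fusion and the functional relations, and Section~\ref{sec:eq} introduces the integral equations. Section~\ref{sec:dom} contains the theorem on the zeros, which is the new ingredient. The three main theorems are stated and proved in Section~\ref{sec:main}. An estimate for large auxiliary spin and a dilogarithm computation are left to the appendices.

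\section{Review of the higher spin model}\label{sec:model}

\subsection{Fusion}
Let $V_a$ be the irreducible representation of $sl_2$ of dimension $a+1$. It has an orthonormal basis $|0\rangle,\dots,|a\rangle$ with $S^z|j\rangle=(\frac a2-j)|j\rangle$. The Lax operator on $V_a\otimes\C^2$ is
\begin{equation}
L_a(u)=u+i\,\mathbf S\cdot\boldsymbol\sigma=\begin{pmatrix}u+iS^z& iS^-\\ iS^+&u-iS^z\end{pmatrix}.
\end{equation}
Fix $\ell\geq1$ and let $V=V_\ell=\mathrm{Sym}^\ell\C^2$. Put
\[
I_a=\left\{\tfrac{|a-\ell|}2+1,\ \tfrac{|a-\ell|}2+2,\ \dots,\ \tfrac{a+\ell}2\right\},
\]
a set with $\min(a,\ell)$ elements. By~\cite{KRS}, the product
\begin{equation}\label{eq:fusion}
L_{a,1}\bigl(u-i\tfrac{\ell-1}2\bigr)\,L_{a,2}\bigl(u-i\tfrac{\ell-3}2\bigr)\cdots L_{a,\ell}\bigl(u+i\tfrac{\ell-1}2\bigr)
\end{equation}
preserves $V_a\otimes V\subset V_a\otimes(\C^2)^{\otimes\ell}$, and its restriction is $\chi_a(u)R_a(u)$. Here $\chi_a(u)=\prod_{j=1}^{\ell-a}\bigl(u+i\frac{\ell-a+1-2j}2\bigr)$, which is $1$ for $a\geq\ell$, and
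\begin{equation}\label{eq:R}
R_a(u)=\sum_J\ \prod_{r\in I_a,\ r\leq J}\bigl(u-\ih+ir\bigr)\prod_{r\in I_a,\ r>J}\bigl(u-\ih-ir\bigr)\ \Pi_J\ ,
\end{equation}
where $\Pi_J$ projects onto total spin $J$. The matrix $R_\ell(u)$ commutes with the exchange $P$ of the two factors of $V\otimes V$. If $C$ denotes the rotation by $\pi$ about the $y$ axis, it satisfies
\begin{equation}\label{eq:cross}
R_\ell(u)^\dagger=(-1)^\ell R_\ell(-\bar u)\ ,\qquad R_\ell(u)^{t_1}=(-1)^\ell C_1R_\ell(-u)C_1^{-1}\ .
\end{equation}

\subsection{Transfer matrices}
Take $2m$ sites whose spectral parameters $\theta_1,\dots,\theta_{2m}$ are, in any order, the numbers
\begin{equation}\label{eq:theta}
\xi_k\pm iy_k\ ,\qquad \xi_k\in\R,\quad 0\leq y_k<1\qquad(k=1,\dots,m)\ .
\end{equation}
Let $z\in[0,1]$ be a twist. The fused transfer matrices act on $V^{\otimes2m}$ and are defined by
\begin{equation}
T_a(u)=\Tr_{V_a}\Bigl(z^{a/2-S^z}R_{a,1}(u-\theta_1)\cdots R_{a,2m}(u-\theta_{2m})\Bigr)\ .
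\end{equation}
They commute with each other and with the total spin $S^z_{\rm tot}$. We have $T_0=1$, and $T_a(u)$ is a polynomial of degree $2m\min(a,\ell)$ with scalar leading coefficient $1+z+\dots+z^a$.

For spin $\frac12$ sites with arbitrary parameters $\zeta_k$, the commuting matrices $W_a(u)=\Tr_{V_a}\bigl(z^{a/2-S^z}\prod_kL_{a,k}(u-\zeta_k)\bigr)$ obey the classical relation~\cite{KR,KP,KNS}
\[
W_a(u+\ih)W_a(u-\ih)=W_{a-1}(u)W_{a+1}(u)+z^aW_0\bigl(u+i\tfrac{a+1}2\bigr)W_0\bigl(u-i\tfrac{a+1}2\bigr)\ .
\]
Replace each $\theta_k$ by $\ell$ sites as in~\eqref{eq:fusion}, restrict to $V^{\otimes2m}$, and divide by the factors $\chi_a$. The result is the \emph{$T$-system}
\begin{equation}\label{eq:T}
T_a(u+\ih)\,T_a(u-\ih)=p_a(u)\,T_{a-1}(u)\,T_{a+1}(u)+z^a\varphi_a(u)\ ,\qquad a\geq1\ ,
\end{equation}
where $p_a=1$ for $a\neq\ell$, $p_\ell=p$, and
\begin{equation}
p(u)=\prod_{k=1}^m\bigl((u-\xi_k)^2+y_k^2\bigr)\ ,\qquad\varphi_a(u)=\prod_{r\in I_a}p(u+ir)\,p(u-ir)\ .
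\end{equation}
Since $r\geq1>y_k$, we have
\begin{equation}\label{eq:signs}
p_a(u)\geq0\quad\text{and}\quad\varphi_a(u)>0\qquad\text{for }u\in\R\ .
\end{equation}

By an \emph{eigenvalue} we mean a sequence $\tau=(\tau_a)_{a\geq0}$ of scalar polynomials such that $T_a(u)v=\tau_a(u)v$ for some $v\neq0$ and all $a,u$. It satisfies~\eqref{eq:T}. It has \emph{weight zero} if $v$ can be chosen with $S^z_{\rm tot}v=0$. By commutativity, every eigenvalue of a single matrix $T_a(u)$ is of the form $\tau_a(u)$.

\begin{lemma}\label{lem:cont}
Let $(\theta^{(n)},z^{(n)})\to(\theta,z)$. Every sequence of eigenvalues at the parameters $(\theta^{(n)},z^{(n)})$ has a subsequence converging, coefficient by coefficient, to an eigenvalue at $(\theta,z)$. Every eigenvalue at $(\theta,z)$ is the limit of such a sequence. Both statements also hold for eigenvalues of weight zero.
\end{lemma}

\begin{proof}
The coefficients $A_j$ of $T_1(u)$ commute, so $\det(t-\sum c_jA_j)$ is the product of the linear forms $t-\sum c_j\lambda_j$ over their joint eigenvalues $(\lambda_j)$. By boundedness and unique factorization, the multiset of joint eigenvalues depends continuously on the parameters. This proves the claims for $\tau_1$. Equation~\eqref{eq:T} determines $\tau_2,\tau_3,\dots$ from $\tau_1$ by dividing by polynomials of fixed degree with leading coefficient at least $1$. The same argument applies on the subspace $S^z_{\rm tot}=0$.
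\end{proof}

\subsection{The vertex model and the spin chain}
Let
\begin{equation}
\Rc(x)=\sum_{J=0}^\ell\ \prod_{j=1}^J\frac{j-x}{j+x}\ \Pi_J\ ,\qquad\kappa(x)=\prod_{j=1}^\ell(j+x)\ .
\end{equation}
Then $R_\ell(\ih-ix)=i^\ell\kappa(x)P\Rc(x)$. The vertex weights of the spin $\ell/2$ model are the entries of $P\Rc(x)$, with $0<x<1$. On a cylinder of even circumference $N$ its transfer matrix is
\begin{equation}\label{eq:t}
t_N(x)=\bigl(i^\ell\kappa(x)\bigr)^{-N}\,T_\ell(\ih-ix)\qquad\text{with }2m=N,\ \theta_k=0,\ z=1\ .
\end{equation}
The matrix $t_N(0)$ is the cyclic shift, and $t_N(0)^{-1}t_N'(0)=-H_N$, where
\begin{equation}
H_N=\sum_{k\in\mathbb Z/N\mathbb Z}\mathsf h_{k,k+1}\ ,\qquad\mathsf h=2\sum_{J=1}^\ell\Bigl(1+\frac12+\dots+\frac1J\Bigr)\Pi_J\ .
\end{equation}
With $Q=\mathbf S_1\cdot\mathbf S_2$, one has $\mathsf h=2Q+\frac32$ for $\ell=1$, and $\mathsf h=\frac12(Q-Q^2)+3$ for $\ell=2$.

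For the parameters in~\eqref{eq:t}, the relations~\eqref{eq:cross} give $T_\ell(u)^\dagger=T_\ell(\bar u)$. So the polynomials $\tau_\ell$ are real, and $t_N(x)$, $H_N$ and $S^z_{\rm tot}$ have a common orthonormal eigenbasis.

\begin{lemma}\label{lem:trotter}
There are constants $x_0,C_0>0$, depending only on $\ell$, such that the eigenvalues $\lambda(x)$ of $t_N(x)$ and $E$ of $H_N$ on a common eigenvector satisfy
\[
\bigl|\log|\lambda(x)|+xE\bigr|\leq C_0Nx^2\qquad(-x_0\leq x\leq x_0)\ .
\]
\end{lemma}

\begin{proof}
There is $C=C(\ell)$ such that $\|T_a(u)\|\leq C^N$ for $a\leq\ell+1$ and $|u|\leq1$. Here~\eqref{eq:T} reads
\[
\tau_\ell(u+\ih)\tau_\ell(u-\ih)=u^N\tau_{\ell-1}(u)\tau_{\ell+1}(u)+\prod_{j=1}^\ell(u^2+j^2)^N\ .
\]
For $|u|\leq r=\min\bigl(\frac12,\frac38C^{-2}\bigr)$ the right hand side has modulus at least $\frac12(\frac34)^N$. Hence $\log|\lambda(x)|$ is harmonic in the complex disc $|x|\leq r$, and is $O(N)$ there. Its second derivatives are therefore $O(N)$ for $|x|\leq r/2$. Finally $|\lambda(0)|=1$ and $\lambda'(0)/\lambda(0)=-E$.
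\end{proof}

\section{The integral equations}\label{sec:eq}

\subsection{The Poisson formula}
Let $\Sigma=\{u\in\C:|\operatorname{Im}u|\leq\frac12\}$. For $|w|<\frac12$ put
\begin{equation}
K_w(u)=\frac{\cos\pi w\,\cosh\pi u}{\sinh^2\pi u+\cos^2\pi w}\ ,\qquad s(u)=\hf K_0(u)=\frac1{2\cosh\pi u}\ .
\end{equation}
The kernel $K_w$ is the sum of the Poisson kernels of the two sides of $\Sigma$ at the point $iw$. Its Fourier transform is
\begin{equation}\label{eq:Khat}
\int_\R K_w(u)\cos\omega u\,du=\frac{\cosh\omega w}{\cosh(\omega/2)}\ .
\end{equation}
In particular $s$ has total mass $\frac12$. For a nonzero polynomial $f$ and $u\in\R$, subharmonicity of $\log|f|$ gives
\begin{equation}\label{eq:poisson}
\log|f(u+iw)f(u-iw)|\leq\int_\R K_w(u-v)\log\bigl|f(v+\ih)f(v-\ih)\bigr|\,dv\ .
\end{equation}
If $f$ has no zeros in $\Sigma$, then equality holds. In that case any continuous branch of $\arg f$ on $\Sigma$ is bounded and harmonic, so
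\begin{equation}\label{eq:poissonarg}
\arg f(u)=\int_\R s(u-v)\Bigl(\arg f(v+\ih)+\arg f(v-\ih)\Bigr)dv\ .
\end{equation}

\subsection{A comparison principle}
\begin{defi}\label{def:sol}
Let $D\geq0$ be a bounded continuous function on $\R$, and let $h\geq0$. Put $D_\ell=D$ and $D_a=1$ for $a\neq\ell$. A \emph{solution with data $(D,h)$} is a sequence of bounded continuous real functions $X_a$ on $\R$, with $X_0=0$, such that
\begin{gather}
e^{X_a}=1+D_a\exp\bigl(s*X_{a-1}+s*X_{a+1}\bigr)\qquad(a\geq1)\ ,\label{eq:TBA}\\
\lim_{a\to\infty}X_a(u)/a=2h\quad\text{uniformly in }u\ .\label{eq:bc}
\end{gather}
\end{defi}

In the usual notation $X_a=\log(1+Y_a)$. Existence and uniqueness for finite systems of this type are studied in~\cite{HR}. For the infinite system we use the following elementary fact.

\begin{lemma}\label{lem:convex}
Suppose that $\delta_0=0$, that $2\delta_a\leq\delta_{a-1}+\delta_{a+1}$ for $a\geq1$, and that $\delta_a=o(a)$. Then $\delta_a\leq0$ for all $a$.
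\end{lemma}

\begin{proof}
By convexity $\delta_a/a$ is nondecreasing, and its limit is $0$.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $X$ and $\tilde X$ be solutions with data $(D,h)$ and $(\tilde D,h)$. If $D\leq e^\varepsilon\tilde D$ with $\varepsilon\geq0$, then $X_a\leq\tilde X_a+2\varepsilon\min(a,\ell)$. In particular there is at most one solution with given data.
\end{lemma}

\begin{proof}
Let $\delta_a=\sup_u(X_a-\tilde X_a)_+$, which is $o(a)$ by~\eqref{eq:bc}. Since $s$ has mass $\frac12$, Equation~\eqref{eq:TBA} gives $\delta_a\leq\varepsilon\mathbf 1_{a=\ell}+\frac12(\delta_{a-1}+\delta_{a+1})$. Apply Lemma~\ref{lem:convex} to $\delta_a-2\varepsilon\min(a,\ell)$.
\end{proof}

\section{The dominant eigenvalue}\label{sec:dom}

\subsection{Statement}
\begin{defi}
An eigenvalue $\tau$ is \emph{positive} if every $\tau_a$ has real coefficients and no zeros in $\Sigma$.
\end{defi}

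In that case $\tau_a>0$ on $\R$. For example, let $\ell=m=z=1$ and $\theta_1=\theta_2=0$. The singlet has $\tau_a(u)=(a+1)\bigl(u^2+\frac{a(a+2)}4\bigr)$ for $a\geq1$, so its eigenvalue is positive.

\begin{thm}\label{thm:dom}
Let the spectral parameters be as in~\eqref{eq:theta}, and let $z=e^{-2h}$ with $h\geq0$. There is an eigenvalue $\tau^*$ of weight zero with the following properties:
\begin{enumerate}
\item[(i)] $\tau^*$ is positive;
\item[(ii)] for every eigenvalue $\tau$, every $a$, every $u\in\R$ and every real $|w|<\frac12$,
\[
|\tau_a(u+iw)\,\tau_a(u-iw)|\leq|\tau^*_a(u+iw)|^2\ ;
\]
\item[(iii)] the functions $X_a(u)=\log\bigl(|\tau^*_a(u+\ih)|^2/z^a\varphi_a(u)\bigr)$ form the solution with data $(D,h)$, where
\begin{equation}\label{eq:D}
D(u)=\prod_{k=1}^m\frac{\cosh\pi(u-\xi_k)-\cos\pi y_k}{\cosh\pi(u-\xi_k)+\cos\pi y_k}\ .
\end{equation}
\end{enumerate}
\end{thm}

To control all values of $a$ at once we need the next lemma, which is proved in Appendix~\ref{app:large}. Let $\nu_a(u)=(u^2+a^2/4)^{\ell m}$.

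\begin{lemma}\label{lem:large}
Fix the spectral parameters.
\begin{enumerate}
\item[(a)] There is $C$ such that $\|T_a(u)\|\leq C(1+z+\dots+z^a)|\nu_a(u)|$ for all large $a$, all $u\in\Sigma$ and all $z\in[0,1]$.
\item[(b)] On the subspace $S^z_{\rm tot}=0$ we have $T_a(u)/\nu_a(u)\to1/(1-z)$ as $a\to\infty$, uniformly for $u\in\Sigma$ and for $z$ in compact subsets of $[0,1)$.
\end{enumerate}
\end{lemma}

\subsection{Existence of a positive eigenvalue}

\begin{lemma}\label{lem:start}
If $z=0$ and all $y_k>0$, there is a positive eigenvalue of weight zero.
\end{lemma}

\begin{proof}
At $z=0$ we have $T_a(u)=\langle0|R_{a,1}\cdots R_{a,2m}|0\rangle$. Each factor conserves weight, and $|0\rangle$ is the highest weight vector of $V_a$. So $T_a(u)$ cannot decrease the total weight of the sites $k,\dots,2m$, for any $k$. All the $T_a(u)$ are therefore triangular for a common ordering of the product basis. In a diagonal entry the auxiliary state remains $|0\rangle$ throughout.

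By~\eqref{eq:fusion}, the diagonal entry of $\langle0|R_a(u)|0\rangle$ is $\prod_{r\in I_a}\bigl(u\pm i(r-\frac12)\bigr)$ on the highest and on the lowest weight vector of $V$, respectively. Choose the highest vector at the sites with $\operatorname{Im}\theta_k<0$ and the lowest at the other sites. We get an eigenvalue of weight zero,
\[
\tau_a(u)=\prod_{k=1}^m\prod_{r\in I_a}\Bigl((u-\xi_k)^2+\bigl(y_k+r-\hf\bigr)^2\Bigr)\ .
\]
It is positive because $y_k+r-\frac12>\frac12$.
\end{proof}

\begin{lemma}\label{lem:closed}
An eigenvalue with $z>0$ which is a limit of positive eigenvalues is positive.
\end{lemma}

\begin{proof}
The limit $\tau_a$ is real and nonzero. By Hurwitz's theorem it has no zeros in the interior of $\Sigma$, so $\tau_a>0$ on $\R$. For $u\in\R$, Equations~\eqref{eq:T} and~\eqref{eq:signs} then give
\[
|\tau_a(u\pm\ih)|^2=p_a(u)\tau_{a-1}(u)\tau_{a+1}(u)+z^a\varphi_a(u)>0\ .
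\]
So there are no zeros on the boundary of $\Sigma$ either.
\end{proof}

The transfer matrices are not Hermitian in general, so a perturbation of a real eigenvalue might fail to be real. The next lemma excludes this.

\begin{lemma}\label{lem:real}
Let $\tau$ be an eigenvalue such that, for every $a$, the polynomial $\tau_a$ has no zeros in $\Sigma$ and $|\arg\tau_a|\leq\pi/6$ on $\R$. Then $\tau$ is positive.
\end{lemma}

\begin{proof}
Extend $\arg\tau_a$ continuously from $\R$ to $\Sigma$, and let $\varepsilon_a=\sup_\R|\arg\tau_a|$. For $v\in\R$, the right hand side of~\eqref{eq:T} is a nonnegative multiple of $\tau_{a-1}(v)\tau_{a+1}(v)$ plus a nonnegative number, and it is not zero. Its principal argument therefore has modulus at most $\varepsilon_{a-1}+\varepsilon_{a+1}\leq\pi/3$.

This principal argument equals $\arg\tau_a(v+\ih)+\arg\tau_a(v-\ih)$. Indeed, the two functions are continuous and agree modulo $2\pi$, and both tend to $0$ as $v\to+\infty$, since the leading coefficient of $\tau_a$ is positive. Now~\eqref{eq:poissonarg} gives $2\varepsilon_a\leq\varepsilon_{a-1}+\varepsilon_{a+1}$. Since $\varepsilon_0=0$ and the sequence is bounded, Lemma~\ref{lem:convex} shows that every $\varepsilon_a$ vanishes.
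\end{proof}

\begin{prop}\label{prop:exist}
If $0\leq z<1$ and all $y_k>0$, there is a positive eigenvalue of weight zero.
\end{prop}

\begin{proof}
Fix the spectral parameters, and let $\mathcal Z\subset[0,1)$ be the set of twists for which the statement holds. It contains $0$ by Lemma~\ref{lem:start}, and it is closed in $[0,1)$ by Lemmas~\ref{lem:cont} and~\ref{lem:closed}. We show that it is open.

Let $z_0\in\mathcal Z$, with positive eigenvalue $\tau^0$. By Lemma~\ref{lem:cont} there are eigenvalues $\tau^z$ of weight zero tending to $\tau^0$ as $z\to z_0$. By Lemma~\ref{lem:large}(b) there is $a_0\geq2$ such that
\[
\Bigl|\frac{\tau^z_a(u)}{\nu_a(u)}-\frac1{1-z}\Bigr|<\frac12\qquad(a\geq a_0,\ u\in\Sigma)
\]
for all $z$ near $z_0$. For each of the finitely many $a<a_0$, the polynomials $\tau^z_a$ and $\tau^0_a$ have the same degree, and $\tau^0_a$ has no zeros in $\Sigma$. Hence $\tau^z_a/\tau^0_a\to1$ uniformly on $\Sigma$. So for $z$ close to $z_0$ the eigenvalue $\tau^z$ satisfies the hypotheses of Lemma~\ref{lem:real}, and $z\in\mathcal Z$.
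\end{proof}

\subsection{Dominance}
\begin{prop}\label{prop:dominate}
If $z<1$, a positive eigenvalue $\tau^*$ of weight zero has property \textup{(ii)} of Theorem~\ref{thm:dom}.
\end{prop}

\begin{proof}
Let $\tau$ be any eigenvalue, of any weight, and put
\[
\delta_a=\sup_{u\in\R}\Bigl(\log\frac{|\tau_a(u)|}{\tau^*_a(u)}\Bigr)_+\ .
\]
Each $\delta_a$ is finite, because the two polynomials have the same degree. The sequence is bounded, by part (a) of Lemma~\ref{lem:large} for $\tau$ and part (b) for $\tau^*$. For $v\in\R$, Equations~\eqref{eq:T} and~\eqref{eq:signs} give
\begin{equation}\label{eq:boundary}
\bigl|\tau_a(v+\ih)\tau_a(v-\ih)\bigr|\leq e^{\delta_{a-1}+\delta_{a+1}}\,\tau^*_a(v+\ih)\tau^*_a(v-\ih)\ .
\end{equation}
Apply~\eqref{eq:poisson} with $w=0$, as an inequality for $\tau_a$ and as an equality for $\tau^*_a$. This yields $2\delta_a\leq\delta_{a-1}+\delta_{a+1}$, so all $\delta_a$ vanish by Lemma~\ref{lem:convex}. Property (ii) now follows from~\eqref{eq:boundary} and~\eqref{eq:poisson} for general $w$.
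\end{proof}

\subsection{The proof of Theorem~\ref{thm:dom}}
Approximate the given parameters by parameters with $z<1$ and all $y_k>0$. By Proposition~\ref{prop:exist} and Lemma~\ref{lem:cont}, their positive eigenvalues converge along a subsequence to an eigenvalue $\tau^*$ of weight zero. It is positive by Lemma~\ref{lem:closed}. Every eigenvalue is a limit along the same subsequence, so (ii) follows from Proposition~\ref{prop:dominate}.

The derivation of (iii) from (i) is the method of~\cite{KP}. Each $X_a$ is continuous and bounded, since $|\tau^*_a(u+\ih)|^2$ and $\varphi_a(u)$ are positive polynomials of the same degree. By the equality case of~\eqref{eq:poisson}, and by~\eqref{eq:T},
\begin{equation}\label{eq:logtau}
\log\tau^*_a=s*(X_a+\log\varphi_a)-ah\ ,\qquad e^{X_a}-1=\frac{p_a\,\tau^*_{a-1}\tau^*_{a+1}}{z^a\varphi_a}\ .
\end{equation}
Substituting the first relation in the second gives~\eqref{eq:TBA}, with
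\[
\log D_a=\log p_a-\log\varphi_a+s*\log(\varphi_{a-1}\varphi_{a+1})\ .
\]
This expression is additive over the pairs~\eqref{eq:theta}. So we may take $m=1$, $\xi_1=0$ and, by continuity, $y_1=y>0$. Then $\varphi_a=\prod_{r\in I_a}(u^2+(r+y)^2)(u^2+(r-y)^2)$. We use
\begin{equation}\label{eq:frullani}
\log(u^2+b^2)=2\int_0^\infty\bigl(e^{-\omega}-e^{-b\omega}\cos\omega u\bigr)\frac{d\omega}\omega\qquad(b>0)\ .
\end{equation}
The sums $\sigma_a=\sum_{r\in I_a}e^{-r\omega}=(e^{-|a-\ell|\omega/2}-e^{-(a+\ell)\omega/2})/(e^\omega-1)$ satisfy
\[
\sigma_{a-1}+\sigma_{a+1}-2\cosh(\omega/2)\,\sigma_a=-\mathbf 1_{a=\ell}\,e^{-\omega/2}\ .
\]
The terms $e^{-\omega}$ from~\eqref{eq:frullani} cancel in $\log D_a$. With~\eqref{eq:Khat} we find $D_a=1$ for $a\neq\ell$, and
\begin{align*}
\log D_\ell(u)&=-2\int_0^\infty\Bigl(e^{-\omega y}-\frac{e^{-\omega/2}\cosh\omega y}{\cosh(\omega/2)}\Bigr)\cos\omega u\,\frac{d\omega}\omega\\
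&=-2\int_0^\infty\frac{\sinh\omega(\hf-y)}{\cosh(\omega/2)}\cos\omega u\,\frac{d\omega}\omega=\log\frac{\cosh\pi u-\cos\pi y}{\cosh\pi u+\cos\pi y}\ .
\end{align*}

It remains to check~\eqref{eq:bc}. For large $a$, the functions $\varphi_a(u)$ and $|\nu_a(u+\ih)|^2$ are comparable, uniformly in $u\in\R$. If $h>0$, Lemma~\ref{lem:large}(b) gives $X_a=2ah+O(1)$. If $h=0$, Lemma~\ref{lem:large}(a) gives $0\leq X_a\leq2\log(a+1)+O(1)$. \qed

\section{Thermodynamics}\label{sec:main}

\subsection{The main results}
Let
\begin{equation}
g(x)=-2\int_0^\infty\frac{1-e^{-\ell\omega}}{e^{2\omega}-1}\,\frac{\sinh\omega x}{\omega}\,d\omega\ ,\qquad e_\ell=-g'(0)=\psi\bigl(1+\tfrac\ell2\bigr)-\psi(1)\ ,
\end{equation}
where $\psi=\Gamma'/\Gamma$. Thus $e_1=2-2\log2$ and $e_2=1$. The thermodynamics of the chain is described by
\begin{equation}\label{eq:F}
F(\beta,h)=\lim_{N\to\infty}\frac1N\log\Tr\exp\bigl(-\beta H_N+2hS^z_{\rm tot}\bigr)\ .
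\end{equation}
The limit exists, as it does for any translation invariant finite range interaction, and it is even in $h$. The antiferromagnet corresponds to $\beta>0$ and the ferromagnet to $\beta<0$.

\begin{thm}\label{thm:free}
Let $\ell\geq1$, $\beta\in\R$ and $h\geq0$. The TBA equations~\eqref{eq:TBA}--\eqref{eq:bc} with
\[
D(u)=\exp\Bigl(-\frac{\pi\beta}{\cosh\pi u}\Bigr)
\]
have a unique solution $X$, and
\[
F(\beta,h)=-\beta e_\ell+\int_\R\frac{X_\ell(u)}{2\cosh\pi u}\,du\ .
\]
\end{thm}

Let $\Lambda_N(x)$ be the spectral radius of $t_N(x)$, and let $E_N$ be the lowest eigenvalue of $H_N$.

\begin{thm}\label{thm:cyl}
Let $N\geq2$ be even. The equations~\eqref{eq:TBA}--\eqref{eq:bc} with $D(u)=\tanh^N(\pi u/2)$ and $h=0$ have a unique solution $X$. For $0<x<1$,
\begin{align}
\log\Lambda_N(x)&=Ng(x)+\frac12\int_\R\frac{\sin\pi x\,\cosh\pi u}{\sinh^2\pi u+\sin^2\pi x}\,X_\ell(u)\,du\ ,\label{eq:Lambda}\\
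E_N&=Ne_\ell-\frac\pi2\int_\R\frac{\cosh\pi u}{\sinh^2\pi u}\,X_\ell(u)\,du\ .\label{eq:E}
\end{align}
\end{thm}

\begin{thm}\label{thm:c}
Let $c=3\ell/(\ell+2)$. As $N\to\infty$ through even integers,
\[
\log\Lambda_N(x)=Ng(x)+\frac{\pi c\,\sin\pi x}{6N}+o\Bigl(\frac1N\Bigr)\ ,\qquad E_N=Ne_\ell-\frac{\pi^2c}{6N}+o\Bigl(\frac1N\Bigr)\ .
\]
As $\beta\to+\infty$ with $h$ fixed,
\[
F(\beta,h)=-\beta e_\ell+\frac1\beta\Bigl(\frac c6+\frac{\ell h^2}{\pi^2}\Bigr)+o\Bigl(\frac1\beta\Bigr)\ .
\]
\end{thm}

\begin{rmk}
These are the terms predicted by conformal field theory~\cite{Aff,BCN} for velocity $\pi$. The coefficient of $h^2$ is the one expected of an $SU(2)$ current algebra of level $\ell$.
\end{rmk}

We shall use the identity
\begin{equation}\label{eq:bulk}
\sum_{j=1}^\ell\int_0^\infty\Bigl(e^{-\omega}-e^{-j\omega}\frac{\cosh\omega(\hf-x)}{\cosh(\omega/2)}\Bigr)\frac{d\omega}\omega=\log\kappa(x)+g(x)\ ,
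\end{equation}
valid for $-\frac12<x<1$. It follows from~\eqref{eq:frullani} at $u=0$ and from
\[
e^{-\omega x}\cosh(\omega/2)-\cosh\omega(\hf-x)=-e^{-\omega/2}\sinh\omega x\ .
\]

\subsection{The proof of Theorem~\ref{thm:cyl}}
Apply Theorem~\ref{thm:dom} with $2m=N$, $\theta_k=0$ and $z=1$. Then~\eqref{eq:D} is $\tanh^N(\pi u/2)$, so the solution exists. It is unique by Lemma~\ref{lem:compare}.

Let $w=\frac12-x$. All the polynomials $\tau_\ell$ are real here, so property (ii) says that $|\tau_\ell(iw)|\leq|\tau_\ell^*(iw)|$. Therefore $\Lambda_N(x)=\kappa(x)^{-N}|\tau^*_\ell(iw)|$. The equality case of~\eqref{eq:poisson} gives
\[
2\log|\tau^*_\ell(iw)|=\int_\R K_w\,(\log\varphi_\ell+X_\ell)\,du\ ,\qquad\varphi_\ell(u)=\prod_{j=1}^\ell(u^2+j^2)^N\ .
\]
By~\eqref{eq:frullani}, \eqref{eq:Khat} and~\eqref{eq:bulk}, the term containing $\varphi_\ell$ equals $2N(\log\kappa(x)+g(x))$. This proves~\eqref{eq:Lambda}.

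By Lemma~\ref{lem:trotter}, $\log\Lambda_N(x)=-xE_N+O(x^2)$ as $x\downarrow0$ for fixed $N$. Divide~\eqref{eq:Lambda} by $x$ and let $x\downarrow0$. Since $X_\ell(u)=O(u^2)$ at the origin, dominated convergence gives~\eqref{eq:E}. \qed

\subsection{The proof of Theorem~\ref{thm:free}}
We use the quantum transfer matrix~\cite{MSuz,Klu,JSuz}. For large $m$ let $x=\beta/2m$ and $y=\frac12-x$, so that $0<y<1$. For even $N$ define
\[
Z_{N,m}=\Tr\Bigl(\bigl(t_N(x)t_N(x)^\dagger\bigr)^me^{2hS^z_{\rm tot}}\Bigr)\ .
\]
Compute this trace in the common eigenbasis. Lemma~\ref{lem:trotter} gives
\begin{equation}\label{eq:unif}
\Bigl|\frac1N\log Z_{N,m}-\frac1N\log\Tr e^{-\beta H_N+2hS^z_{\rm tot}}\Bigr|\leq\frac{C_0\beta^2}{2m}\qquad\text{for all even }N\ .
\end{equation}

By~\eqref{eq:t}, $\kappa(x)^{2mN}Z_{N,m}$ is the partition function of a torus with $2m$ rows and $N$ columns. The vertices are $R_\ell(iy)$ and $R_\ell(-iy)$ on alternate rows, and each column carries the twist $e^{2hS^z}=e^{\ell h}z^{\ell/2-S^z}$, where $z=e^{-2h}$. Since $R_\ell$ commutes with $P$, reading the torus column by column gives
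\[
Z_{N,m}=\kappa(x)^{-2mN}e^{\ell hN}\Tr\bigl(T_\ell(0)^N\bigr)\ .
\]
Here $T_\ell$ acts on $2m$ sites with spectral parameters $\mp iy$ and twist $z$.

By Theorem~\ref{thm:dom}(ii), the spectral radius of this matrix is $\tau^*_\ell(0)$. For any matrix $A$, the upper limit of $|\Tr A^N|^{1/N}$ along even $N$ is the spectral radius. Hence
\[
\limsup_N\frac1N\log Z_{N,m}=\ell h-2m\log\kappa(x)+\log\tau^*_\ell(0)\ .
\]
Now $\varphi_\ell=\prod_{j=1}^\ell(u^2+(j+y)^2)^m(u^2+(j-y)^2)^m$. Equations~\eqref{eq:frullani}, \eqref{eq:Khat} and~\eqref{eq:bulk} give $\int s\log\varphi_\ell=2m(\log\kappa(x)+g(x))$. Combining this with~\eqref{eq:logtau} and~\eqref{eq:unif}, we obtain
\begin{equation}\label{eq:Fm}
F(\beta,h)=2m\,g\Bigl(\frac\beta{2m}\Bigr)+\int_\R s\,X^{(m)}_\ell\,du+O\Bigl(\frac1m\Bigr)\ ,
\end{equation}
where $X^{(m)}$ is the solution with data $(D^{(m)},h)$ and
\[
D^{(m)}(u)=\Bigl(\frac{\cosh\pi u-\sin\pi x}{\cosh\pi u+\sin\pi x}\Bigr)^m\ .
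\]

As $m\to\infty$, $\log D^{(m)}$ converges uniformly to $-\pi\beta/\cosh\pi u$. By Lemma~\ref{lem:compare}, the sequence $X^{(m)}_a(u)$ is Cauchy, uniformly in both $a$ and $u$. Its limit $X$ therefore satisfies~\eqref{eq:TBA} and~\eqref{eq:bc}, and it is the only solution by the same lemma. Letting $m\to\infty$ in~\eqref{eq:Fm} completes the proof. \qed

\subsection{The proof of Theorem~\ref{thm:c}}\label{sec:scaling}
For $D=1$ and $D=0$ the solutions are constant in $u$. They are, respectively,
\[
X^+_a=2\log\frac{\sinh(a+1)h}{\sinh h}\ ,\qquad X^-_a=\begin{cases}2\log\dfrac{\sin\frac{(a+1)\pi}{\ell+2}}{\sin\frac{\pi}{\ell+2}}&\text{if }a\leq\ell\ ,\\[3mm] X^+_{a-\ell}&\text{if }a\geq\ell\ ,\end{cases}
\]
where $X^+_a=2\log(a+1)$ if $h=0$. For $\beta>0$, the functions $D$ of Theorems~\ref{thm:free} and~\ref{thm:cyl} are even and take values in $[0,1]$. By Lemma~\ref{lem:compare} and~\eqref{eq:TBA}, the functions $X_a$ are even and
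\begin{equation}\label{eq:squeeze}
X^-_a\leq X_a\leq X^+_a\ ,\qquad X_\ell\leq CD\ ,
\end{equation}
with $C$ depending only on $\ell$ and $h$.

Let $\mu=2\pi\beta$ in the first case and $\mu=2N$ in the second, and put $u_0=\frac1\pi\log\mu$. As $\mu\to\infty$,
\[
D(u+u_0)\to\hat D(u)=\exp(-e^{-\pi u})
\]
locally uniformly, and $D(u+u_0)\leq\hat D(u)^{1/2}$ for $u\geq-u_0$. For each $a$, the functions $s*X_a$ are bounded and Lipschitz, uniformly in $\mu$. So along a subsequence all the functions $X_a(u+u_0)$ converge locally uniformly. By~\eqref{eq:squeeze} the limit $\hat X$ is a solution with data $(\hat D,h)$. This solution is unique, so the whole family converges. The following value is computed in Appendix~\ref{app:dilog}.

\begin{prop}\label{prop:I}
We have $\displaystyle I:=\int_\R e^{-\pi u}\hat X_\ell(u)\,du=\frac{\pi c}6+\frac{\ell h^2}\pi$.
\end{prop}

Each of the three integrals in Theorems~\ref{thm:free} and~\ref{thm:cyl}, with its prefactor and without its sign, has the form $\int\rho X_\ell\,du$. The weight $\rho$ is even, and $\rho(u)\sim\alpha e^{-\pi u}$ as $u\to+\infty$, with $\alpha=1$, $\sin\pi x$ and $\pi$, respectively. By~\eqref{eq:squeeze} the interval $|u|\leq1$ contributes an amount exponentially small in $\mu$. This includes the singular weight in~\eqref{eq:E}, because $\tanh^N(\pi u/2)\leq Cu^2\tanh^{N-2}(\pi/2)$ there. On the rest of the line we shift by $u_0$ and use dominated convergence:
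\[
\int_\R\rho X_\ell\,du=\frac{2\alpha I}\mu+o\Bigl(\frac1\mu\Bigr)\ .
\]
The three expansions follow from Proposition~\ref{prop:I}. \qed

\section{Final remarks}

\subsection{The anisotropic model}
We have not treated $q\neq1$, and in particular not the combinatorial point of~\cite{FB}. The $T$-system keeps its form, but Lemma~\ref{lem:large} has to be replaced. At roots of unity a natural substitute is the truncation of the system used in~\cite{KSS}.

\subsection{Higher rank}
The $T$-systems of other simple Lie algebras are also free of subtractions~\cite{KNS}. It would be interesting to extend Theorem~\ref{thm:dom} to their quantum transfer matrices.

\subsection{Excited states}
Theorem~\ref{thm:c} gives the central charge but not the scaling dimensions. These should come from eigenvalues with a fixed number of zeros in $\Sigma$. For such eigenvalues the two terms on the right of~\eqref{eq:T} need not have the same sign, and our argument does not apply as it stands.

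\appendix

\section{Large auxiliary spin}\label{app:large}

\begin{proof}[Proof of Lemma~\ref{lem:large}]
For $a\geq\ell$, the matrix $T_a(u)$ is the restriction of $W_a(u)$ on $M=2m\ell$ sites of spin $\frac12$, with parameters $\zeta_k$ independent of $a$. It is enough to prove the estimates for $W_a$. A matrix element of $W_a(u)$ in the spin basis is
\[
\sum_{j=0}^az^j\langle j|B_1\cdots B_M|j\rangle\ ,
\]
where each $B_k$ is one of the operators $u-\zeta_k\pm iS^z$ and $iS^\pm$. Only states $|j'\rangle$ with $|j'-j|\leq M$ occur in the $j$th term.

For $a\geq2$ and $u\in\Sigma$, both $|u+ia/2|$ and $|u-ia/2|$ are comparable to $|u|+a$. A factor $u-\zeta_k\pm iS^z$ therefore contributes
\[
\bigl(u\pm\tfrac{ia}2\bigr)\Bigl(1+O\bigl(\tfrac{j+1}a\bigr)\Bigr)\ .
\]
The nonzero entries of $S^\pm$ are $\sqrt{j'(a+1-j')}$, so a factor $iS^\pm$ contributes $O\bigl(\sqrt{a(j+1)}\bigr)$. Since $j\leq a$, every factor is $O(|u|+a)$. This proves (a).

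Now restrict to weight zero. A diagonal matrix element has $M/2$ factors of each sign, so its $j$th term is $z^j\nu_a(u)\bigl(1+O(\frac{j+1}a)\bigr)$. An off-diagonal element contains a factor $iS^\pm$, so its $j$th term is $z^j\nu_a(u)\,O\bigl(\sqrt{(j+1)/a}\bigr)$. Summing over $j$ proves (b).
\end{proof}

\section{The dilogarithm computation}\label{app:dilog}

The computation is the usual one~\cite{KR,KP}. We include it because the system is infinite, and the remainder has to be controlled. The Rogers dilogarithm
\[
\mathcal L(t)=-\frac12\int_0^t\Bigl(\frac{\log(1-v)}v+\frac{\log v}{1-v}\Bigr)dv
\]
satisfies $\mathcal L(t)+\mathcal L(1-t)=\pi^2/6$. We use the known identity~\cite{KR,Kir}
\begin{equation}\label{eq:dilog}
\sum_{a=1}^{\ell-1}\mathcal L\left(\frac{\sin^2\frac\pi{\ell+2}}{\sin^2\frac{(a+1)\pi}{\ell+2}}\right)=\frac{\pi^2}6\,(c-1)\ .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:I}]
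Write $X$ for $\hat X$. The functions $X_a$ are smooth by~\eqref{eq:TBA}. Since $\hat D$ is increasing, Lemma~\ref{lem:compare} applied to $X$ and its translates shows that each $X_a$ is nondecreasing. The limits at $\pm\infty$ are constant solutions with $D=1$ and $D=0$, so $X_a(\pm\infty)=X_a^\pm$.

Let $\eta_a=\log(e^{X_a}-1)$. Then
\[
\eta_a=-\mathbf 1_{a=\ell}\,e^{-\pi u}+s*(X_{a-1}+X_{a+1})\ ,\qquad 2\frac d{du}\mathcal L(1-e^{-X_a})=\eta_a'X_a-\eta_aX_a'\ .
\]
Integrate the second relation over $\R$ and sum over $1\leq a\leq A$, with $A>\ell$. The term $-e^{-\pi u}$ contributes $2\pi I$ after an integration by parts, since $X_\ell\leq C\hat D$. Because $s$ is even, $\int X_a\,(s*X_b')=\int X_b'\,(s*X_a)$. So the convolution terms cancel in pairs, except for the last one, and
\begin{equation}\label{eq:sum}
2\sum_{a=1}^A\Bigl(\mathcal L(1-e^{-X^+_a})-\mathcal L(1-e^{-X^-_a})\Bigr)=2\pi I+B_A\ ,
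\end{equation}
where
\[
B_A=\int_\R\Bigl(X_{A+1}'\,(s*X_A)-X_A'\,(s*X_{A+1})\Bigr)du\ .
\]
Since $X^-_a=X^+_{a-\ell}$ for $a\geq\ell$, the sum in~\eqref{eq:sum} telescopes. By~\eqref{eq:dilog} it tends to
\[
\frac{\ell\pi^2}6-\sum_{a=1}^{\ell-1}\mathcal L(1-e^{-X^-_a})=\frac{\pi^2c}6\ .
\]
It remains to show that $B_A\to-2\ell h^2$.

Let $d_A=X_{A+1}-X_A-2h$. We claim that $d_A\to0$ uniformly. If $h=0$, this follows from~\eqref{eq:squeeze}. If $h>0$, then~\eqref{eq:squeeze} shows that the functions $f_a=X_a-2ah$ are uniformly bounded, and~\eqref{eq:TBA} gives
\[
f_a=s*(f_{a-1}+f_{a+1})+o(1)\qquad\text{uniformly as }a\to\infty\ .
\]
Any sequence of translates $f_{a+a_n}(u+u_n)$ with $a_n\to\infty$ therefore has a locally uniformly convergent subsequence. The limit is a bounded continuous function on $\mathbb Z\times\R$ satisfying $f_a=s*(f_{a-1}+f_{a+1})$. By the Choquet--Deny theorem~\cite{CD}, a bounded continuous function on a locally compact abelian group which is fixed by convolution with a probability measure is invariant under the support of that measure. Here the support is $\{\pm1\}\times\R$, which generates $\mathbb Z\times\R$. So every such limit is constant, and the claim follows.

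Substituting $X_{A+1}=X_A+2h+d_A$ and integrating by parts gives
\[
B_A=-h\,(X_A^+-X_A^-)+\Bigl[d_A\,(s*X_A)\Bigr]_{-\infty}^{+\infty}-2\int_\R X_A'\,(s*d_A)\,du\ .
\]
We have $\int|X_A'|=X_A^+-X_A^-\to2\ell h$. So the first term tends to $-2\ell h^2$ and the last term tends to $0$. The middle term is $O(A^{-1}\log A)$ if $h=0$, and is exponentially small if $h>0$, by the formulas for $X^\pm$. Hence $2\pi I=\pi^2c/3+2\ell h^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aff} I.~Affleck, \emph{Universal term in the free energy at a critical point and the conformal anomaly}, Phys. Rev. Lett. \textbf{56} (1986), 746--748.

\bibitem{Bab} H.~M. Babujian, \emph{Exact solution of the isotropic Heisenberg chain with arbitrary spins: thermodynamics of the model}, Nucl. Phys. B \textbf{215} (1983), 317--336.

\bibitem{BCN} H.~W.~J. Bl\"ote, J.~L. Cardy, and M.~P. Nightingale, \emph{Conformal invariance, the central charge, and universal finite-size amplitudes at criticality}, Phys. Rev. Lett. \textbf{56} (1986), 742--745.

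\bibitem{CFK} A.~Caradoc, O.~Foda, and N.~Kitanine, \emph{Higher spin vertex models with domain wall boundary conditions}, J. Stat. Mech. (2006), P03012.

\bibitem{CD} G.~Choquet and J.~Deny, \emph{Sur l'\'equation de convolution $\mu=\mu*\sigma$}, C. R. Acad. Sci. Paris \textbf{250} (1960), 799--801.

\bibitem{DKKMT} H.~Duminil-Copin, K.~K. Kozlowski, D.~Krachun, I.~Manolescu, and T.~Tikhonovskaia, \emph{On the six-vertex model's free energy}, Comm. Math. Phys. \textbf{395} (2022), 1383--1430.

\bibitem{DKLM} H.~Duminil-Copin, K.~K. Kozlowski, P.~Lammers, and I.~Manolescu, \emph{Gaussian free field convergence of the six-vertex model with $-1\leq\Delta\leq-\frac12$}, arXiv:2603.06268.

\bibitem{FB} T.~Fonseca and F.~Balogh, \emph{The higher spin generalization of the 6-vertex model with domain wall boundary conditions and Macdonald polynomials}, arXiv:1210.4527.

\bibitem{Gau} M.~Gaudin, \emph{Thermodynamics of the Heisenberg--Ising ring for $\Delta\geq1$}, Phys. Rev. Lett. \textbf{26} (1971), 1301--1304.

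\bibitem{GGKS} F.~G\"ohmann, S.~Goomanee, K.~K. Kozlowski, and J.~Suzuki, \emph{Thermodynamics of the spin-1/2 Heisenberg--Ising chain at high temperatures: a rigorous approach}, Comm. Math. Phys. \textbf{377} (2020), 623--673.

\bibitem{HR} L.~Hilfiker and I.~Runkel, \emph{Existence and uniqueness of solutions to Y-systems and TBA equations}, Ann. Henri Poincar\'e \textbf{21} (2020), 941--991.

\bibitem{Kir} A.~N. Kirillov, \emph{Dilogarithm identities}, Prog. Theor. Phys. Suppl. \textbf{118} (1995), 61--142.

\bibitem{KR} A.~N. Kirillov and N.~Yu. Reshetikhin, \emph{Exact solution of the integrable XXZ Heisenberg model with arbitrary spin, I and II}, J. Phys. A \textbf{20} (1987), 1565--1597.

\bibitem{Klu} A.~Kl\"umper, \emph{Free energy and correlation lengths of quantum chains related to restricted solid-on-solid lattice models}, Ann. Physik \textbf{1} (1992), 540--553.

\bibitem{KP} A.~Kl\"umper and P.~A. Pearce, \emph{Conformal weights of RSOS lattice models and their fusion hierarchies}, Physica A \textbf{183} (1992), 304--350.

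\bibitem{Koz} K.~K. Kozlowski, \emph{On condensation properties of Bethe roots associated with the XXZ chain}, Comm. Math. Phys. \textbf{357} (2018), 1009--1069.

\bibitem{KRS} P.~P. Kulish, N.~Yu. Reshetikhin, and E.~K. Sklyanin, \emph{Yang--Baxter equation and representation theory: I}, Lett. Math. Phys. \textbf{5} (1981), 393--403.

\bibitem{KNS} A.~Kuniba, T.~Nakanishi, and J.~Suzuki, \emph{T-systems and Y-systems in integrable systems}, J. Phys. A \textbf{44} (2011), 103001.

\bibitem{KSS} A.~Kuniba, K.~Sakai, and J.~Suzuki, \emph{Continued fraction TBA and functional relations in XXZ model at root of unity}, Nucl. Phys. B \textbf{525} (1998), 597--626.

\bibitem{JSuz} J.~Suzuki, \emph{Spinons in magnetic chains of arbitrary spins at finite temperatures}, J. Phys. A \textbf{32} (1999), 2341--2359.

\bibitem{MSuz} M.~Suzuki, \emph{Transfer-matrix method and Monte Carlo simulation in quantum spin systems}, Phys. Rev. B \textbf{31} (1985), 2957--2965.

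\bibitem{Tak} M.~Takahashi, \emph{One-dimensional Heisenberg model at finite temperature}, Prog. Theor. Phys. \textbf{46} (1971), 401--415.

\bibitem{Takh} L.~A. Takhtajan, \emph{The picture of low-lying excitations in the isotropic Heisenberg chain of arbitrary spins}, Phys. Lett. A \textbf{87} (1982), 479--482.

\bibitem{YY} C.~N. Yang and C.~P. Yang, \emph{One-dimensional chain of anisotropic spin-spin interactions, I and II}, Phys. Rev. \textbf{150} (1966), 321--339.

\end{thebibliography}
\end{document}
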